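\documentclass[11pt,a4paper]{amsart}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{lem}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}_2}
\newcommand{\A}{\mathcal{A}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Hop}{\mathcal{H}}
\newcommand{\CZ}{\operatorname{CZ}}
\newcommand{\ECH}{\operatorname{ECH}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\lk}{\operatorname{lk}}
\newcommand{\slk}{\operatorname{sl}}
\newcommand{\inte}{\operatorname{int}}

\begin{document}

\title{Hopf orbits and isotopy classes of symplectic embeddings into cylinders}
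\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We classify up to isotopy the symplectic embeddings of a dynamically convex domain in $\R^4$ into a cylinder of any given width. Every embedding is isotopic to one that touches a smaller cylinder along an unknotted Reeb orbit of index three, and filtered embedded contact homology in degree two is a complete invariant. This strengthens a theorem of Edtmair, which decides when an embedding exists.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Symplectic embeddings}

Give $\R^4=\C^2$ the Liouville form $\lambda_0=\frac12\sum_j(x_jdy_j-y_jdx_j)$ and the symplectic form $\omega=d\lambda_0$. For $a>0$ let
\[
B(a)=\{\pi|z|^2\le a\},\qquad Z(a)=\{\pi|z_1|^2\le a\},\qquad Z^\circ(a)=\inte Z(a).
\]
For a compact set $X$, let $\E(X,a)$ be the space of symplectic embeddings $X\to Z^\circ(a)$, and let $\pi_0\E(X,a)$ be the set of their isotopy classes. Embeddings and isotopies of $X$ are always defined on some neighbourhood of $X$. The \emph{cylindrical capacity} $c_Z(X)$ is the infimum of all $a$ for which $\E(X,a)$ is non-empty. This paper determines $\pi_0\E(X,a)$ for a large class of domains.

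Isotopy problems have been studied mostly for toric domains. McDuff \cite{McD09} proved that the space of embeddings of one four-dimensional ellipsoid into another is connected, and Cristofaro-Gardiner \cite{CG} extended this to embeddings of concave into convex toric domains. On the other hand, Floer--Hofer--Wysocki \cite{FHW} found non-isotopic embeddings of a polydisk. More examples are due to Hind \cite{Hi} and Gutt--Usher \cite{GU}. These examples bound the number of isotopy classes from below, but do not list the classes.

\subsection{Embeddings into cylinders}

A \emph{star-shaped domain} is a compact domain $X\subset\R^4$ whose smooth boundary is transverse to the radial vector field. Then $\lambda_0$ is a contact form on $\partial X$. A closed Reeb orbit $\gamma$ has an action $\A(\gamma)=\int_\gamma\lambda_0$ and a Conley--Zehnder index $\CZ(\gamma)$. We compute the index in a global trivialization and extend it lower semicontinuously to degenerate orbits. The domain is \emph{dynamically convex} if all closed orbits have index at least $3$. This holds if $X$ is uniformly convex \cite{HWZ98}. A \emph{Hopf orbit} is a simple unknotted orbit with self-linking number $-1$.

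\begin{definition}
A symplectic embedding $\phi:X\to Z(\A(\gamma))$ is \emph{tangent along} the orbit $\gamma$ if $\phi(\gamma)\subset\partial Z(\A(\gamma))$.
\end{definition}

Edtmair \cite[Theorem 1.7]{Ed} proved that a dynamically convex domain embeds into $Z(a)$ if and only if it has a Hopf orbit of action at most $a$. For each Hopf orbit $\gamma$, his construction gives an embedding $\phi_\gamma$ tangent along $\gamma$. The least action of a Hopf orbit is the first ECH capacity by Hryniewicz--Hutchings--Ramos \cite{HHR}. For uniformly convex domains it is the least action of any closed orbit, by Abbondandolo--Edtmair--Kang \cite{AEK}.

Our first result says that up to isotopy there are no other embeddings.

\begin{theorem}\label{thm:normal}
Let $X\subset\R^4$ be dynamically convex and let $a>0$.
\begin{enumerate}
\item If $\gamma$ is a Hopf orbit of action less than $a$, then any two embeddings tangent along $\gamma$ are isotopic in $Z^\circ(a)$.
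\item Every symplectic embedding $X\to Z^\circ(a)$ is isotopic in $Z^\circ(a)$ to $\phi_\gamma$, for some Hopf orbit $\gamma$ of index $3$ and action less than $a$.
\end{enumerate}
\end{theorem}

\subsection{A complete invariant}

Let $\ECH_2^{<a}(X)$ be the embedded contact homology of $\partial X$ over $\F$, in degree $2$ and action less than $a$. If $\partial X$ is degenerate or not smooth, it is defined as a direct limit. Through its cobordism map, an embedding $\phi\in\E(X,a)$ determines a class $\Phi(\phi)\in\ECH_2^{<a}(X)$ which depends only on the isotopy class of $\phi$. The definitions are in \S\ref{ss:ech}. We write $\F[T]$ for the vector space with basis $T$.

\begin{theorem}\label{thm:ech}
Let $X\subset\R^4$ be a dynamically convex domain or an arbitrary convex body, and let $a>0$. Then the linear map
\begin{equation}\label{eq:main}
\Phi:\F[\pi_0\E(X,a)]\longrightarrow\ECH_2^{<a}(X)
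\end{equation}
is injective. In particular, two embeddings $\phi,\phi'\in\E(X,a)$ are isotopic if and only if $\Phi(\phi)=\Phi(\phi')$. If $X$ is nondegenerate or a convex body, then \eqref{eq:main} is an isomorphism.
\end{theorem}

In the last case the number of isotopy classes is thus the dimension of $\ECH_2^{<a}(X)$. The equality of $c_Z$ with the first ECH capacity \cite{Ed,HHR} records only the value of $a$ above which this number is positive.

For nondegenerate $X$ the classification can be stated in terms of orbits. Fix a generic admissible almost complex structure on $\R\times\partial X$. Let $\Hop(a)$ be the set of Hopf orbits of index $3$ and action less than $a$. Call $\gamma,\gamma'\in\Hop(a)$ \emph{adjacent} if there are a Hopf orbit $h$ of index $4$ and action less than $a$, a holomorphic cylinder from $h$ to $\gamma$, and one from $h$ to $\gamma'$. Let $\sim$ be the equivalence relation generated by adjacency.

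\begin{theorem}\label{thm:graph}
If $X$ is nondegenerate and dynamically convex, then $\gamma\mapsto\phi_\gamma$ induces a bijection $\Hop(a)/{\sim}\to\pi_0\E(X,a)$.
\end{theorem}

\subsection{Counting isotopy classes}

\begin{cor}\label{cor:count}
Let $X$ be dynamically convex. Suppose that every Hopf orbit of action at most $a$ and index at most $4$ is nondegenerate of index $3$. Then $\gamma\mapsto\phi_\gamma$ is a bijection $\Hop(a)\to\pi_0\E(X,a)$.
\end{cor}

For example, let $X=\{\pi|z|^2\le f([z])\}$, where $f$ is a Morse function on $\C P^1$ which is $C^2$-close to $1$. The orbits of action near $1$ are the circles over the critical points. For $a$ slightly larger than $\min f$, there is exactly one isotopy class for each global minimum of $f$.

Next let $\Omega\subset\R^2_{\ge0}$ be the region under the graph of a non-increasing concave function. Suppose it meets the axes in intervals of lengths $0<p\le q$. Put
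\[
X_\Omega=\{z\mid(\pi|z_1|^2,\pi|z_2|^2)\in\Omega\},\qquad m=\max_{\mu\in\Omega}(\mu_1+\mu_2).
\]

\begin{cor}\label{cor:toric}
Every symplectic embedding $X_\Omega\to Z^\circ(a)$ is isotopic to the identity map or to $(z_1,z_2)\mapsto(z_2,z_1)$. The number of isotopy classes is $0$ if $a\le p$, it is $2$ if $q<a\le m$, and it is $1$ otherwise.
\end{cor}

For a polydisk $m=p+q$, so the two embeddings considered in \cite{FHW} represent all classes in a cylinder.

We do not prove that \eqref{eq:main} is surjective for degenerate non-convex domains. We also leave open the following question.

\begin{question}
Do the Hopf orbits of higher index, together with their covers, determine the higher homology of $\E(X,a)$?
\end{question}

\subsection{Overview of the proofs}

\noindent{\bf Tethers.} A tether for an embedding $\phi$ is a symplectic annulus outside $\phi(X)$ which joins the image of an orbit $\gamma$ to the boundary of the cylinder. The embedding $\phi_\gamma$ has an obvious one.

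\smallskip\noindent{\bf Uniqueness.} The main step shows that two embeddings with tethers at the same Hopf orbit are isotopic. We compactify the cylinder to $S^2\times\C$. A surface of section bounded by $\gamma$ lets us enclose $\phi(X)$ and the tether in a thin neighbourhood whose boundary is fibred by symplectic spheres. This is an ambient form of Eliashberg's handle attachment along the binding of an open book \cite{El}. Gromov's foliation extends the fibration to the outside. There the two symplectic forms can be joined after adding a large form from the base, as in Thurston's construction and McDuff's inflation \cite{McD98}. The added area is harmless because the base $\C$ has infinite area.

\smallskip\noindent{\bf Holomorphic cylinders.} The cobordism map provides every embedding with a tether. Positivity of intersections shows that a tether determines $\Phi$. A holomorphic cylinder counted by the differential moves a tether from one orbit to another. The use of filtered Floer homology to distinguish embeddings goes back to \cite{FHW}. The detection of Hopf orbits by the $U$ map is from \cite{HHR}.

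\smallskip\noindent{\bf Organization.} Section \ref{s:prelim} collects the results we quote. Section \ref{s:tether} proves uniqueness, and Section \ref{s:curves} proves the classification under a nondegeneracy assumption. Section \ref{s:proofs} removes this assumption and deduces the results stated above.

\section{Preliminaries}\label{s:prelim}

\subsection{Global surfaces of section}

Let $X$ be star-shaped and write $Y=\partial X$ and $\lambda=\lambda_0|_Y$, with Reeb field $R$. We identify $\R\times Y$ with $\C^2\setminus\{0\}$ by $(s,y)\mapsto e^{s/2}y$, so that $\lambda_0=e^s\lambda$. An orbit has index at least $3$ exactly when its rotation number exceeds $1$. Hence
\begin{equation}\label{eq:covers}
\CZ(\gamma)\ge3\quad\Longrightarrow\quad\CZ(\gamma^k)\ge2k+1\quad\text{for all }k\ge1.
\end{equation}

Call a simple orbit $\gamma$ \emph{binding} if it bounds a $\partial$-strong disk-like global surface of section $\Sigma$ in the sense of \cite[Definition 2.3]{Ed}. Let $\overline Y$ be the blow-up of $Y$ along $\gamma$, to which $R$ extends tangentially to the boundary. For binding $\gamma$, the lift of $\Sigma$ is a fibre of a fibration
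\begin{equation}\label{eq:theta0}
\Theta_0:\overline Y\to\R/2\pi\Z\qquad\text{with}\qquad d\Theta_0(R)>0\ \text{ on all of }\overline Y,
\end{equation}
see \cite[\S2.2]{Ed}. So every other orbit links $\gamma$ positively. An orbit with linking number one is a section of this solid torus, and is therefore unknotted.

\begin{theorem}\label{thm:quoted}
\begin{enumerate}
\item Every Hopf orbit of a dynamically convex domain is binding {\rm(\cite{Hr} and \cite[Proposition 2.8]{FH})}.
\item For every binding orbit $\gamma$ of a star-shaped domain there is an embedding $\phi_\gamma$ tangent along $\gamma$ {\rm(\cite[Theorem 1.3]{Ed} and its proof; see also the introduction of \cite{AEK})}.
\end{enumerate}
\end{theorem}

\begin{lem}\label{lem:model}
Let $\gamma$ be binding.
\begin{enumerate}
\item Near $\gamma$ there are coordinates $(w_1,w_2)\in\C^2$ preserving $\lambda_0$, in which $\gamma=\{\pi|w_1|^2=\A(\gamma),\,w_2=0\}$ and $\R\times\gamma=\{w_2=0\}$. The coordinate $w_2$ induces the Seifert framing.
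\item There is a fibration $\Theta:Y\setminus\gamma\to\R/2\pi\Z$ by open disks with $d\Theta(R)>0$, and with $\Theta=\arg w_2$ near $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
By \cite[Lemma 3.12]{Ed}, $\gamma$ has a tubular neighbourhood in $Y$ with coordinates $(t,z)\in\R/\Z\times\C$ inducing the Seifert framing, such that
\[
\lambda=H\,dt+\tfrac12|z|^2\,d\arg z .
\]
Here each $H(t,\cdot)$ has a nondegenerate maximum at $0$, with value $\A(\gamma)$. The functions $w_1=\sqrt{e^sH/\pi}\,e^{2\pi it}$ and $w_2=e^{s/2}z$ prove (1).

The maximum being nondegenerate, $d\arg z(R)$ is bounded below by a positive constant near $\gamma$. The difference $g=\Theta_0-\arg z$ lifts to a smooth real function near $\partial\overline Y$. Put $r=|z|$ and $\Theta=\arg z+\chi(r)g$, where $\chi$ vanishes near $0$ and equals $1$ outside a small interval. Then
\[
d\Theta(R)=(1-\chi)\,d\arg z(R)+\chi\,d\Theta_0(R)+g\,\chi'(r)\,dr(R).
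\]
We have $dr(R)=O(r)$, and a logarithmic cut-off makes $|r\chi'|$ as small as we wish. So $d\Theta(R)>0$. The linear homotopy from $\Theta_0$ to $\Theta$ consists of fibrations of $\overline Y$, so the fibres are disks.
\end{proof}

\subsection{Embedded contact homology}\label{ss:ech}

Our general reference is \cite{Hu14}. Suppose that $Y$ is nondegenerate, and fix a generic admissible almost complex structure on $\R\times Y$. The ECH index of an orbit set $\alpha=\{(\gamma_i,m_i)\}$ is
\begin{equation}\label{eq:I}
I(\alpha)=\sum_im_i^2\slk(\gamma_i)+\sum_{i\ne j}m_im_j\lk(\gamma_i,\gamma_j)+\sum_i\sum_{k=1}^{m_i}\CZ(\gamma_i^k).
\end{equation}
The complex defining $\ECH^{<a}_*(X)$ is graded by $I$. Its generators are the orbit sets of total action less than $a$ in which hyperbolic orbits have multiplicity one.

Suppose $\phi$ embeds $X$ into the interior of a nondegenerate star-shaped domain $X'$. Then $X'\setminus\inte\phi(X)$ is an exact cobordism, whose completion we identify with $\C^2\setminus\{\phi(0)\}$. On it we use $\omega$-compatible almost complex structures which agree with the chosen cylindrical ones on a neighbourhood of $\phi(X\setminus\{0\})$ and on a neighbourhood of $\C^2\setminus\inte X'$.

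In a symplectization or such a cobordism, every non-constant holomorphic curve has a positive end. A connected curve of genus $g$ with ends at $\gamma_i^\pm$ has Fredholm index
\begin{equation}\label{eq:ind}
\ind=2g-2+\sum_i\bigl(\CZ(\gamma_i^+)+1\bigr)-\sum_j\bigl(\CZ(\gamma_j^-)-1\bigr).
\end{equation}
We use the following standard facts.

\begin{enumerate}
\item[(E1)] A holomorphic current in $\R\times Y$ from $\alpha$ to $\beta$ has $I(\alpha)-I(\beta)\ge0$, with equality only for unions of trivial cylinders. Suppose the difference is $1$, or it is $2$ and $\alpha,\beta$ are generators. Then the current is a disjoint union of trivial cylinders and an embedded curve whose Fredholm index equals the difference \cite[Proposition 3.7]{Hu14}. The differential $\partial$ counts currents of the first kind. The chain map $U$ counts those of the second kind through a generic point.

\item[(E2)] For a generic almost complex structure on a cobordism, a somewhere injective curve $C$ from $\alpha$ to $\beta$ satisfies $0\le\ind C\le I(\alpha)-I(\beta)$. If equality holds on the right, then $C$ is embedded \cite[\S3.4]{Hu14}.

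\item[(E3)] There is a degree preserving map $\phi^*:\ECH_*^{<a}(X')\to\ECH_*^{<a}(X)$. It is invariant under isotopies of $\phi$ and respects composition. It commutes with $U$ and fixes $[\emptyset]$. For every almost complex structure as above, it is induced by a chain map whose $(\alpha,\beta)$ entry vanishes unless there is a broken holomorphic current from $\alpha$ to $\beta$. See \cite[Theorem 1.9]{HT}, \cite{Hu14} and \cite[\S3]{Hu16}.

\item[(E4)] Two curves without common component satisfy $0\le C\cdot C'=\ell_+-\ell_-$, where $\ell_\pm$ is the linking number in $S^3$ of their slices far out in the positive or negative end. If $C\cdot C'=0$, they are disjoint. Let $\gamma$ be simple with $\slk(\gamma)=-1$. Consider an end at $\gamma^k$ which is not part of a trivial cylinder, and let $w$ be the linking number of its slice with $\gamma$. Then
\[
w\le\lfloor\CZ(\gamma^k)/2\rfloor-k\ \text{ at a positive end},\qquad w\ge\lceil\CZ(\gamma^k)/2\rceil-k\ \text{ at a negative end}.
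\]
For $k=1$, the end and a non-trivial $\R$-translate of it also have linking number $w$. See \cite{HWZ95,Si}.
\end{enumerate}

The interiors of the ellipsoids $E=\{\pi|z_1|^2/a'+\pi|z_2|^2/b\le1\}$, with $a'<a<b$ and $b/a'$ irrational, exhaust $Z^\circ(a)$. The shortest orbit $e=\partial E\cap\{z_2=0\}$ is a Hopf orbit of index $3$. It generates $\ECH_2^{<a}(E)=\F$, and $Ue=\emptyset$. For $\phi\in\E(X,a)$ choose $E$ with $\phi(X)\subset\inte E$ and define
\[
\Phi(\phi)=\phi^*[e]\in\ECH_2^{<a}(X).
\]
An inclusion of two such ellipsoids sends generator to generator, because it commutes with $U$. So $\Phi(\phi)$ is independent of $E$ and is an isotopy invariant.

Now let $X$ be any star-shaped domain, or a convex body with $0$ in its interior. Choose nondegenerate star-shaped domains $X_k$ with $X_{k+1}\subset\inte X_k$ and $\bigcap_kX_k=X$. By our convention on neighbourhoods,
\begin{equation}\label{eq:limit}
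\pi_0\E(X,a)=\varinjlim\pi_0\E(X_k,a).
\end{equation}
We put $\ECH_2^{<a}(X)=\varinjlim\ECH_2^{<a}(X_k)$ and define $\Phi$ as the limit of the maps for the $X_k$. Any two such sequences are interleaved, so the choice does not matter. For nondegenerate $X$ one recovers the previous definitions by taking dilates of $X$.

\subsection{Two theorems of Gromov}

Let $M=S^2\times\C$, where $S^2$ has area $a$. Put $S=\{\infty\}\times\C$ and identify $M\setminus S$ symplectically with $Z^\circ(a)$. The following facts are due to Gromov \cite{Gr}; see \cite[\S\S9.4--9.5]{MS}.

\begin{enumerate}
\item[(G1)] Let $J$ be a compatible almost complex structure on $M$ which is the product structure outside a compact subset of $Z^\circ(a)$. Then the $J$-holomorphic spheres in the class $[S^2\times\mathrm{pt}]$ are the fibres of a smooth fibration $\varpi:M\to\C$ with $\varpi(\infty,z_2)=z_2$.
\item[(G2)] The group of compactly supported symplectomorphisms of $Z^\circ(a)$ is path connected.
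\end{enumerate}
Statement (G2) follows from the same statement for $\R^4$ by conjugating with dilations.

\section{From tethers to isotopies}\label{s:tether}

\subsection{The uniqueness result}

In this section $X$ is any star-shaped domain.

\begin{definition}
Let $\phi\in\E(X,a)$ and let $\gamma$ be a simple orbit. A \emph{tether} for $\phi$ at $\gamma$ is a properly embedded symplectic surface $P\subset Z^\circ(a)$, diffeomorphic to $[0,1)\times S^1$, such that $P\cap\phi(X)=\partial P=\phi(\gamma)$ and such that $P$ agrees with $\{z_2=0\}$ outside a compact subset of $Z^\circ(a)$. It is \emph{straight} if it agrees with $\phi([0,\varepsilon)\times\gamma)$ near its boundary.
\end{definition}

\begin{prop}\label{prop:unique}
If $\phi_0,\phi_1\in\E(X,a)$ have tethers at the same binding orbit, then they are isotopic in $Z^\circ(a)$.
\end{prop}

\subsection{Constructing tethers}

Suppose $\phi$ is tangent along $\gamma$ and $\A(\gamma)<a$. The hypersurfaces $\phi(Y)$ and $\partial Z(\A(\gamma))$ are tangent along $\phi(\gamma)$, so $\phi(\gamma)$ is a closed characteristic of the latter. After a translation it lies in $\{z_2=0\}$. Then $\{\A(\gamma)\le\pi|z_1|^2<a,\ z_2=0\}$ is a tether. We always normalize $\phi_\gamma$ in this way.

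\begin{lem}\label{lem:tethers}
Let $\phi\in\E(X,a)$ and let $\gamma,h$ be simple orbits. In {\rm(2)} and {\rm(3)} assume that $Y$ is nondegenerate.
\begin{enumerate}
\item If $\phi$ has a tether at $\gamma$, it has a straight one.
\item If $\phi$ has a tether at $h$, and $\R\times Y$ contains an embedded holomorphic cylinder from $h$ to $\gamma$, then $\phi$ has a tether at $\gamma$.
\item If the completion of $E\setminus\inte\phi(X)$ contains an embedded holomorphic cylinder from $e$ to $\gamma$, then $\phi$ has a tether at $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A symplectic surface containing the characteristic $\gamma$ is transverse to $Y$. In tubular coordinates $(t,z)$ around $\gamma$, the tether is therefore a graph $z=\zeta(s,t)$ near its boundary, with $\zeta(0,t)=0$. Replace $\zeta$ by $\chi(s/\delta)\zeta$, where $\chi=0$ near $0$ and $\chi=1$ on $[1,\infty)$. For $s\le\delta$, the new function and its $t$-derivative are $O(\delta)$, and its $s$-derivative is $O(1)$. Since $\partial_t$ spans the kernel of $d\lambda$ along $\gamma$, the form $\omega$ restricts to $(\lambda(\partial_t)+O(\delta))\,ds\wedge dt$ on this part of the graph. It is thus symplectic for small $\delta$.

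(2) Choose a straight tether $P$, and $\varepsilon>0$ so small that $P$ meets $\phi([0,\varepsilon]\times Y)$ only in $\phi([0,\varepsilon]\times h)$. We fit the cylinder $C$ into this collar.

Both ends of $C$ are graphs converging in $C^1$ to trivial cylinders. Cut them off over the intervals $T\le|s|\le T+1$. This gives an embedded cylinder $C_T$ which is trivial for $|s|\ge T+1$. Choose an increasing diffeomorphism $g:[-T-2,T+2]\to[0,\varepsilon]$ with $g'=\varepsilon/4$ on the two cut-off intervals. The map $(s,y)\mapsto(g(s),y)$ pulls $\omega$ back to
\[
e^{g}(g'\,ds\wedge\lambda+d\lambda).
\]
This form is positive on all complex lines, so it is positive on $C_T$ away from the cut-off intervals. On those intervals it is positive for large $T$, because $g'$ is fixed there and $C_T$ tends to a trivial cylinder. Replace $\phi([0,\varepsilon]\times h)$ in $P$ by the image of $C_T\cap\{|s|\le T+2\}$.

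(3) The almost complex structure is cylindrical on $\phi((-\infty,\varepsilon]\times Y)$ for some $\varepsilon>0$. Cut off the negative end as in (2) and compress it into $\phi([0,\varepsilon]\times Y)$, now with $g(s)=s$ near $s=\varepsilon$. In the same way, compress the positive end into a collar outside $\partial E$ which is contained in $Z^\circ(a)$. Then continue along $\R\times e\subset\{z_2=0\}$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:unique}}

Let $\gamma$ be the binding orbit and let $P_0,P_1$ be straight tethers. Their closures $\overline P_i\subset M$ are symplectic disks meeting $S$ only at $(\infty,0)$. By Stokes' theorem both have area $a-\A(\gamma)$. Put $L_i=\phi_i(X)\cup\overline P_i$.

\medskip\noindent{\bf Step 1: Neighbourhoods of $L_0$ and $L_1$.}
Let $Q\subset S^2$ be the disk $\{\pi|z_1|^2\ge\A(\gamma)\}\cup\{\infty\}$, which has the same area. We claim that there is a symplectic embedding $\iota_i$ of a neighbourhood of $Q\times\{0\}\subset M$ into $M$ with these properties:
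\begin{itemize}
\item it maps $Q\times\{0\}$ onto $\overline P_i$;
\item near $\partial Q\times\{0\}$ it is $\phi_i$, written in the coordinates of Lemma \ref{lem:model};
\item near $(\infty,0)$ it is the identity.
\end{itemize}
By Moser's argument there is an area preserving diffeomorphism $Q\to\overline P_i$ with the prescribed germs. Adding a Seifert disk of $\gamma$ to $\overline P_i$ gives a sphere in $M$. Its self-intersection number is zero, since the intersection form of $M$ vanishes. So the Seifert framing extends to a symplectic trivialization of the normal bundle of $\overline P_i$, which we can make standard near $(\infty,0)$. The relative symplectic neighbourhood theorem now gives $\iota_i$.

The maps $\phi_1\phi_0^{-1}$ and $\iota_1\iota_0^{-1}$ agree near $\phi_0(\gamma)$. Together they define a symplectomorphism $\psi$ from a neighbourhood $N$ of $L_0$ onto a neighbourhood of $L_1$. It is the identity near $(\infty,0)$.

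\medskip\noindent{\bf Step 2: Symplectic spheres around $L_0$.}
In this step we identify $X$ with $\phi_0(X)$. We use $\iota_0$ to extend the coordinate $w_2$ along $\overline P_0$, and put $v=\pi|w_2|^2$. Extend the fibration $\Theta$ of Lemma \ref{lem:model} to be independent of $s$ near $Y$, and by $\arg w_2$ near $\overline P_0$. After shrinking $N$, this defines $\Theta$ on $N\setminus L_0$. We have
\begin{equation}\label{eq:pos}
ds\wedge d\Theta\wedge\omega>0\ \text{ near }Y,\qquad dv\wedge d\Theta\wedge\omega>0\ \text{ near }\overline P_0 .
\end{equation}
The first inequality is equivalent to $d\Theta(R)>0$. The second holds because $\omega$ is a product in the chart $\iota_0$.

Near $\gamma$, the complement of $L_0$ is $\{s>0,\,v>0\}$. Let $\mu(s,v)$ be a smoothed minimum on this quadrant. That is, $\mu$ is positive, smooth and homogeneous of degree one, its partial derivatives are non-negative, and $\mu=\min(s,v)$ unless $\frac12<s/v<2$. Define $f=\mu(s,v)$ near $\gamma$. Extend it by $s$ along the rest of $Y$ and by $v$ along the rest of $\overline P_0$. For small $N$ this is a smooth positive function on $N\setminus L_0$, which extends continuously by zero to $L_0$. By \eqref{eq:pos},
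\[
df\wedge d\Theta\wedge\omega>0 .
\]

Hence, for small $\delta>0$, the map $(f,\Theta)$ fibres the compact set $V=\{\delta\le f\le3\delta\}$ by closed symplectic surfaces. Each fibre consists of a disk in a level set of $s$, a disk parallel to $\overline P_0$, and an annulus joining them. So it is a sphere. Near $S$ it has the form $\{z_2=\mathrm{const}\}$. It meets $S$ once and positively, and so it represents $[S^2\times\mathrm{pt}]$. Put $K=L_0\cup\{f\le2\delta\}$.

\medskip\noindent{\bf Step 3: Extending the fibration.}
Choose compatible almost complex structures $J_0,J_1$ as in (G1), such that the spheres in $V$ are $J_0$-holomorphic and $J_1=\psi_*J_0$ on $\psi(V)$. Let $\varpi_0,\varpi_1:M\to\C$ be the resulting fibrations. Both equal $z_2$ where $|z_2|$ is large.

The spheres in $V$ are the fibres of $\varpi_0$ over $\{\delta\le\pi|z_2|^2\le3\delta\}$, and $\varpi_1\circ\psi=\varpi_0$ on $V$. The other fibres are connected and avoid $V$, respectively $\psi(V)$. Therefore $K$ and $\psi(K)$ are the preimages of the disk $\{\pi|z_2|^2\le2\delta\}$ under $\varpi_0$ and $\varpi_1$.

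We may also arrange that $\varpi_i=z_2$ near $S$. For $\zeta$ in a small disk around $\infty\in S^2$, the plane $\{\zeta\}\times\C$ is $J_i$-holomorphic and meets each fibre once. Over this disk the fibres are thus graphs of holomorphic functions of $\zeta$. Let $\kappa:S^2\to S^2$ be a smooth map with non-negative Jacobian which preserves the disk, is the identity outside it, and collapses a smaller disk to $\infty$. Replace $\varpi_i$ by $\varpi_i\circ(\kappa\times\mathrm{id})$. The new fibres are graphs of maps with non-negative Jacobian, so they are still symplectic. If the disk is small enough, the properties in the previous paragraph are unaffected.

The group of compactly supported diffeomorphisms of the plane is contractible \cite{Sm}. So we can extend $\psi|_K$ fibre by fibre to a diffeomorphism $\Psi$ of $M$ which satisfies $\varpi_1\circ\Psi=\varpi_0$ outside $K$ and is the identity outside a compact subset of $Z^\circ(a)$.

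\medskip\noindent{\bf Step 4: Correcting $\Psi$ to a symplectomorphism.}
The closed form $\Psi^*\omega-\omega$ has compact support in $Z^\circ(a)\cong\R^4$ and vanishes on $K$. Since $\phi_0(X)$ is a ball, it equals $d\eta$ for a $1$-form $\eta$ which has compact support in $Z^\circ(a)$ and vanishes near $\phi_0(X)$.

The support of $d\eta$ projects under $\varpi_0$ into a compact annulus $A=\{2\delta\le\pi|z_2|^2\le\rho\}$. Choose a rotation invariant $2$-form $\sigma\ge0$ on $\C$ with compact support, which is positive on $A$ and vanishes for $\pi|z_2|^2\le\delta$. Write $\sigma=d\beta$, where $\beta$ is a radial function times $d\arg z_2$ and vanishes on the same disk. Consider
\[
\omega_u=\omega+u\,d\eta,\qquad\Omega_{u,c}=\omega_u+c\,\varpi_0^*\sigma\qquad(0\le u\le1,\ c\ge0).
\]
Both $\omega$ and $\Psi^*\omega$ are positive on the fibres of $\varpi_0$, and hence so is $\omega_u$. Moreover
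\[
\Omega_{u,c}^2=\omega_u^2+2c\,\omega_u\wedge\varpi_0^*\sigma .
\]
The last term is non-negative, and for $c>0$ it is positive over $A$. Thus $\Omega_{u,c}$ is symplectic if $u\in\{0,1\}$. It is also symplectic for all $u$ if $c$ equals a sufficiently large constant $C$.

Apply Moser's argument along the path
\[
(u,c):\quad(0,0)\to(0,C)\to(1,C)\to(1,0),
\]
using the primitives $u\eta+c\,\varpi_0^*\beta$. The Moser vector field vanishes near $\phi_0(X)$. Outside a compact subset of $Z^\circ(a)$, the forms are products and the vector field is the lift of a bounded vector field on $\C$. So the flow exists and preserves $S$. In that region the second leg of the path acts trivially and the third leg undoes the first.

The resulting diffeomorphism $\Xi$ therefore has compact support in $Z^\circ(a)$, is the identity near $\phi_0(X)$, and satisfies $\Xi^*\Psi^*\omega=\omega$. So $\Psi\circ\Xi$ is a compactly supported symplectomorphism of $Z^\circ(a)$ which takes $\phi_0$ to $\phi_1$. The proposition follows from (G2).\qed

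\section{From holomorphic curves to the classification}\label{s:curves}

\subsection{Statement of the classification}

Call a star-shaped domain \emph{$a$-regular} if it is nondegenerate, all its orbits of action less than $a$ have index at least $3$, and all its Hopf orbits of action less than $a$ and index at most $4$ are binding. A nondegenerate dynamically convex domain is $a$-regular for every $a$.

Throughout this section $X$ is $a$-regular, and $\Hop=\Hop(a)$ and $\sim$ are defined as in the introduction. By \eqref{eq:I}, the elements of $\Hop$ have ECH index $2$.

\begin{prop}\label{prop:class}
The map $\gamma\mapsto\phi_\gamma$ induces a bijection $\Hop/{\sim}\to\pi_0\E(X,a)$. We have $\Phi(\phi_\gamma)=[\gamma]$ for $\gamma\in\Hop$, and the map \eqref{eq:main} is injective.
\end{prop}

\subsection{Curves of low index}

For a chain $x$ of degree $2$, let $\epsilon(x)\in\F$ be the coefficient of $\emptyset$ in $Ux$.

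\begin{lem}\label{lem:low}
In the complex of action less than $a$ the following hold.
\begin{enumerate}
\item The functional $\epsilon$ vanishes on boundaries and on all generators outside $\Hop$. We have $\epsilon(\Phi(\phi))=1$ for every $\phi\in\E(X,a)$.
\item If $\gamma\in\Hop$ occurs in $\partial\alpha$ for a generator $\alpha$, then $\alpha$ is a single Hopf orbit $h$ of index $4$, and there is a holomorphic cylinder from $h$ to $\gamma$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) By \eqref{eq:ind} and \eqref{eq:covers}, a connected curve without negative ends has Fredholm index at least $2$. Equality holds only for a plane asymptotic to a simple orbit of index $3$. So by (E1), $\emptyset$ never occurs in a boundary. Since $U\partial=\partial U$, it follows that $\epsilon\circ\partial=0$. By (E3) we have $U\Phi(\phi)=\phi^*U[e]=[\emptyset]$, and thus $\epsilon(\Phi(\phi))=1$.

If $\epsilon$ is non-zero on a generator, then this generator is a simple orbit $\gamma$ of index $3$ which bounds a holomorphic plane $C$. Since $I(\gamma)=2$, we have $\slk(\gamma)=-1$. By (E4), $0\le C\cdot(\R\times\gamma)=w\le0$. So $C$ misses $\R\times\gamma$, and its projection to $Y$ contracts a longitude of $\gamma$ in $Y\setminus\gamma$. By the loop theorem $\gamma$ is unknotted. Hence $\gamma\in\Hop$.

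(2) The non-trivial part $C$ of a current from $\alpha$ to $\gamma$ is connected and has Fredholm index $1$. By the proof of (1) it has a negative end, which must be $\gamma$. So there are no trivial cylinders. Now \eqref{eq:ind} reads
\[
2g+\sum_i\bigl(\CZ(\gamma_i^+)+1\bigr)=5 .
\]
Thus $C$ is a cylinder whose positive end is an orbit $h$ of index $4$. This orbit is simple by \eqref{eq:covers}. Since $I(h)=3$, we have $\slk(h)=-1$.

It remains to show that $h$ is unknotted. By (E4) the two ends of $C$ have $w_+\le1$ and $w_-\ge1$. Every non-trivial translate $C_s$ satisfies $0\le C\cdot C_s=w_+-w_-$. So $w_\pm=1$, and $C$ is disjoint from all these translates. As $s\to+\infty$ they converge locally to $\R\times\gamma$. Intersections of holomorphic curves persist under perturbation, so $C$ is also disjoint from $\R\times\gamma$. Therefore
\[
0=C\cdot(\R\times\gamma)=\lk(h,\gamma)-w_- .
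\]
Thus $h$ links the binding orbit $\gamma$ once, and is unknotted.
\end{proof}

\subsection{Tethers and cobordism maps}

\begin{lem}\label{lem:cob}
Let $\phi\in\E(X,a)$.
\begin{enumerate}
\item The embedding $\phi$ has a tether at some $\gamma\in\Hop$.
\item If $\phi$ has a tether at $\gamma\in\Hop$, then $\gamma$ is a cycle, $\Phi(\phi)=[\gamma]$ and $\epsilon(\gamma)=1$.
\end{enumerate}
\end{lem}

\begin{proof}
Choose $E$ and an almost complex structure $J$ on the completed cobordism. Let $x$ be the image of $e$ under the chain map in (E3). It is a cycle of degree $2$ with $\epsilon(x)=1$. For each generator $\alpha$ in $x$ there is a broken current from $e$ to $\alpha$.

Since $e$ is the shortest orbit on $\partial E$ and $\alpha\ne\emptyset$, this current has no non-trivial level above the cobordism. Its cobordism level is a single somewhere injective curve $C$ from $e$ to a non-empty orbit set $\alpha'$. The lower levels go from $\alpha'$ to $\alpha$. By (E1),
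\begin{equation}\label{eq:lower}
I(\alpha')\ge2,\quad\text{with equality only if }\alpha'=\alpha .
\end{equation}

(1) Take $J$ generic. By Lemma \ref{lem:low}(1), some $\alpha=\gamma\in\Hop$ occurs in $x$. By (E2), $0\le\ind C\le2-I(\alpha')$. With \eqref{eq:lower} this shows that $\alpha'=\gamma$, that $\ind C=0$ and that $C$ is embedded. By \eqref{eq:ind} its genus is zero. Now apply Lemma \ref{lem:tethers}(3).

(2) Take a straight tether. Choose $E$ so large that the tether agrees with $\{z_2=0\}$ near $\partial E$ and outside it. Extend the tether by trivial half-cylinders to a cylinder $\widehat P$ from $e$ to $\gamma$ in the completion. Choose $J$ so that $\widehat P$ is holomorphic.

We claim that $C=\widehat P$. Otherwise, by unique continuation, no end of $C$ lies in an end of $\widehat P$, and (E4) gives $0\le C\cdot\widehat P=\ell_+-\ell_-$. Since $\CZ(e)=3$, we have $\ell_+\le0$. Each negative end of $C$ contributes at least $1$ to $\ell_-$. For an end at a cover of $\gamma$, this follows from (E4) and \eqref{eq:covers}. For any other end, it holds because $\gamma$ is binding. As $\alpha'\ne\emptyset$, we have a contradiction.

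So $\alpha'=\gamma$, and $\alpha=\gamma$ by \eqref{eq:lower}. Hence $x$ is $0$ or $\gamma$. Since $\epsilon(x)=1$, we get $x=\gamma$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:class}}

Suppose that $\gamma,\gamma'\in\Hop$ are adjacent through $h$. The orbit $h$ is binding, so Theorem \ref{thm:quoted}(2) gives an embedding $\phi_h\in\E(X,a)$ with a tether at $h$. The two cylinders have ECH index $1$ and are therefore embedded. By Lemma \ref{lem:tethers}(2), $\phi_h$ also has tethers at $\gamma$ and at $\gamma'$. By Proposition \ref{prop:unique}, it is isotopic to both $\phi_\gamma$ and $\phi_{\gamma'}$.

So the map $\Hop/{\sim}\to\pi_0\E(X,a)$ is well defined. It is surjective by Lemma \ref{lem:cob}(1) and Proposition \ref{prop:unique}. Lemma \ref{lem:cob}(2) gives $\Phi(\phi_\gamma)=[\gamma]$ and $\epsilon(\gamma)=1$ for all $\gamma\in\Hop$.

Define a linear map $\Pi$ from chains of degree $2$ to $\F[\Hop/{\sim}]$ by sending each $\gamma\in\Hop$ to its equivalence class and all other generators to zero. Let $\alpha$ be a generator of degree $3$. By Lemma \ref{lem:low}(2), the elements of $\Hop$ occurring in $\partial\alpha$ are all equivalent. Their number modulo $2$ is $\epsilon(\partial\alpha)=0$. Hence $\Pi(\partial\alpha)=0$, and $\Pi$ descends to homology. The composition
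\[
\F[\Hop/{\sim}]\longrightarrow\F[\pi_0\E(X,a)]\xrightarrow{\ \Phi\ }\ECH_2^{<a}(X)\xrightarrow{\ \Pi\ }\F[\Hop/{\sim}]
\]
is the identity, and its first arrow is surjective. So the first arrow is bijective and $\Phi$ is injective.\qed

\section{Proofs of the main results}\label{s:proofs}

Theorem \ref{thm:graph} is contained in Proposition \ref{prop:class}. For the other results we approximate. If $X$ is dynamically convex, we choose the domains $X_k$ of \S\ref{ss:ech} so that $\partial X_k\to\partial X$ in $C^\infty$.

\begin{lem}\label{lem:approx}
Let $X$ be dynamically convex.
\begin{enumerate}
\item Any sequence of Hopf orbits $\gamma_k$ of $X_k$ with bounded action and index at most $4$ has a subsequence converging smoothly to a Hopf orbit of $X$.
\item Suppose simple orbits $\gamma_k$ of $X_k$ converge smoothly to a Hopf orbit $\gamma$. Then $\gamma_k$ is binding for large $k$. If $\phi\in\E(X,a)$ has a tether at $\gamma$, then $\phi|_{X_k}$ has a tether at $\gamma_k$ for large $k$.
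\item For every $a$, the domain $X_k$ is $a$-regular for large $k$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) A subsequence converges to a closed orbit of $X$, whose index is at most $4$ by lower semicontinuity. By \eqref{eq:covers} this orbit is simple. So it has the same transverse knot type as $\gamma_k$ for large $k$.

(2) Choose diffeomorphisms $g_k\to\mathrm{id}$, supported in a small fixed neighbourhood of $\partial X$, with $g_k(X)=X_k$ and $g_k(\gamma)=\gamma_k$. The pullbacks of the Reeb fields are tangent to $\gamma$ and converge smoothly to $R$. Their lifts to $\overline Y$ therefore converge too, and \eqref{eq:theta0} holds for them when $k$ is large. So $g_k(\Sigma)$ is a $\partial$-strong global surface of section. Likewise $\phi g_k\phi^{-1}$, extended by the identity, carries a tether at $\gamma$ to a tether at $\gamma_k$, since being symplectic is an open condition.

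(3) Orbits of $X_k$ with action less than $a$ and index at most $2$ cannot exist for infinitely many $k$, because a subsequence would converge to an orbit of $X$ of index at most $2$. The condition on Hopf orbits follows from (1) and (2).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:normal}]
After a translation, an embedding tangent along $\gamma$ has a tether at $\gamma$. So (1) follows from Theorem \ref{thm:quoted}(1) and Proposition \ref{prop:unique}.

For (2), choose $a'<a$ with $\phi\in\E(X,a')$. For large $k$, the domain $X_k$ is $a'$-regular and $\phi\in\E(X_k,a')$. By Lemma \ref{lem:cob}(1), $\phi|_{X_k}$ has a tether in $Z^\circ(a')$ at a Hopf orbit $\gamma_k$ of index $3$ and action less than $a'$. This tether extends along $\{z_2=0\}$ to one in $Z^\circ(a)$.

By Lemma \ref{lem:approx}, a subsequence of the $\gamma_k$ converges to a Hopf orbit $\gamma$ of $X$. It has index $3$ and action at most $a'<a$. For large $k$ in this subsequence, $\phi_\gamma|_{X_k}$ also has a tether at $\gamma_k$. By Proposition \ref{prop:unique}, $\phi$ and $\phi_\gamma$ are isotopic on $X_k$, and hence on $X$.
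\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:ech}]
For dynamically convex $X$, the map \eqref{eq:main} is the direct limit of the corresponding maps for the $X_k$. These are injective for large $k$, by Lemma \ref{lem:approx}(3) and Proposition \ref{prop:class}. So \eqref{eq:main} is injective.

Suppose that $X$ is also nondegenerate. For surjectivity, and nowhere else, we use a recent result on the orbits of such a flow. Every simple orbit has self-linking number $2g-1$, where $g$ is its Seifert genus, and any two simple orbits link positively. This is stated in \cite[Theorem F(i)]{HLW}, where the smooth case is credited to Hryniewicz and Salom\~ao. With \eqref{eq:covers} and \eqref{eq:I} it gives
\[
I(\alpha)\ge\sum_i\Bigl(-m_i^2+\sum_{k=1}^{m_i}(2k+1)\Bigr)=2\sum_im_i .
\]
A generator of degree $2$ is therefore a single simple orbit with $\slk=-1$ and index $3$. Its genus is zero, so it is a Hopf orbit. Thus the classes $[\gamma]=\Phi(\phi_\gamma)$ with $\gamma\in\Hop(a)$ span $\ECH_2^{<a}(X)$.

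If $X$ is a convex body, choose the $X_k$ uniformly convex. They are nondegenerate and dynamically convex, so \eqref{eq:main} is a direct limit of isomorphisms.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:count}]
The map is surjective by Theorem \ref{thm:normal}. For large $k$, the domain $X_k$ has no Hopf orbit of index $4$ and action less than $a$. Otherwise, by Lemma \ref{lem:approx}(1) and the hypothesis, such orbits would converge to a nondegenerate orbit of index $3$, which is impossible. So the relation $\sim$ is trivial for $X_k$.

Distinct orbits $\gamma,\gamma'\in\Hop(a)$ are nondegenerate, and so they continue to distinct Hopf orbits $\gamma_k,\gamma'_k$ of $X_k$ with index $3$ and action less than $a$. By Lemma \ref{lem:approx}(2) and Proposition \ref{prop:unique}, the restrictions of $\phi_\gamma$ and $\phi_{\gamma'}$ to $X_k$ represent the classes of these orbits. By Proposition \ref{prop:class} they are not isotopic on $X_k$ for any large $k$. Now use \eqref{eq:limit}.
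\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:toric}]
Suppose first that the upper boundary of $\Omega$ is a smooth strictly concave graph with finite negative slopes, and that $a\ne m$. Then $X_\Omega$ is dynamically convex \cite{GHR}. Its simple orbits are the two coordinate circles, of actions $p$ and $q$, and tori of orbits over the points with primitive outer normal $(j,k)$, where $j,k\ge1$. The latter have rotation number $j+k$ and action $\max_\Omega(j\mu_1+k\mu_2)\ge m$.

So an orbit of index $3$ is a coordinate circle or has type $(1,1)$. The identity and the exchange of coordinates are tangent along the two coordinate circles. An orbit of type $(1,1)$ is a Hopf fibre on $\partial B(m)$, and $X_\Omega\subset B(m)$, so a unitary map is tangent along it. By Theorem \ref{thm:normal}, every embedding is isotopic to one of these unitary maps.

If $a>m$, they are all isotopic through unitary maps. If $a<m$, only the coordinate circles of action less than $a$ occur. If moreover $q<a$, then $\mu_1+\mu_2$ attains its maximum away from the axes. Both circles then have rotation number in $(1,2)$, and Corollary \ref{cor:count} shows that their classes differ.

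In general, approximate $\Omega$ from outside by regions of this kind, whose invariants $p_k,q_k,m_k$ decrease strictly to $p,q,m$. The restriction maps preserve the two linear embeddings. Passing to the direct limit gives the stated count.
\end{proof}

\end{document}
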